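\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}\newcommand{\bH}{\mathbf H}\newcommand{\bN}{\mathbf N}
\newcommand{\G}{\mathcal G}\newcommand{\m}{\mathfrak m}\newcommand{\an}{\mathrm{an}}
\newcommand{\cyc}{\sum_{\mathrm{cyc}}}
\DeclareMathOperator{\AJ}{AJ}\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\title{Non-triviality of the Darmon--Rotger cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
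\maketitle

{\footnotesize\noindent\textbf{Abstract.} We prove that the Darmon--Rotger cycle on $X_0(p)^3$ has infinite order, even modulo algebraic equivalence, for every prime $p>4\cdot10^{14}$. This answers a question of Lilienfeldt for all but finitely many $p$. Moreover, all but boundedly many newforms of level $p$ occur in the $2$-adic Abel--Jacobi image of the cycle, and its Hecke translates span a subgroup of rank at least $p/12-O(1)$ in the Griffiths group.}

\tableofcontents

\section{Introduction}

This paper concerns a canonical null-homologous cycle on the cube of $X_0(p)$, whose non-triviality is suggested by a root number. We first recall the cycle and the question attached to it. We then state our results, and close the introduction with comments on related work and on what is left open.

\subsection{The Darmon--Rotger cycle and Lilienfeldt's question}

Let $p$ be a prime such that $X=X_0(p)$ has genus $g>0$. Let $\chi$ be the Legendre symbol modulo $p$ and let $K=\Q(\sqrt{\chi(-1)p})$. Consider the closure in $X^3$ of
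\[
\{((E,C_1),(E,C_2),(E,C_3)) : C_1,C_2,C_3\subset E[p]\text{ pairwise distinct}\}.
\]
Since $\mathrm{PSL}_2(\F_p)$ has two orbits on triples of distinct points of $\mathbb P^1(\F_p)$, this curve has two geometric components $\Delta_+$ and $\Delta_-$. They are defined over $K$ and conjugate over $\Q$, and they were introduced by H.~Darmon and V.~Rotger in \cite{DR}. The \emph{Darmon--Rotger cycle} is
\[
\Xi:=\Delta_+-\Delta_-\in\CH^2(X^3_K).
\]
D.~Lilienfeldt proved the following.

\begin{Theorem}[{\cite[Theorems 1.1 and 1.2]{Lil}}]
The cycle $\Xi$ is null-homologous. For any three newforms $f_1,f_2,f_3$ of weight $2$ and level $\Gamma_0(p)$, the root number of $L(f_1\otimes f_2\otimes f_3\otimes\chi,s)$ is $-1$.
\end{Theorem}

The Beilinson--Bloch conjecture therefore predicts cycles of infinite order in the $\chi$-part of $\CH^2(X_K^3)$, and $\Xi$ is the natural candidate. Two questions are left open in \cite[Abstract and \S1.3]{Lil}:
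\begin{itemize}
\item Does $\Xi$ have infinite order?
\item When are the Hecke components of $\Xi$, and their $\ell$-adic Abel--Jacobi images, non-zero?
\end{itemize}
As far as we know, $\Xi$ has not been shown to have infinite order for any $p$.

\subsection{An overview of the results}

Write $H^1(X_{\overline\Q},\overline\Q_2)=\bigoplus_fV_f$, where $f$ runs over the $g$ newforms. The $2$-adic Abel--Jacobi image of $\Xi$ has components
\[
\AJ(\Xi)_{f_1,f_2,f_3}\in H^1(\Q,V_{f_1}\otimes V_{f_2}\otimes V_{f_3}(2)\otimes\chi).
\]

\begin{Theorem}[Proposition \ref{rad}, Theorem \ref{main} and Theorem \ref{griff}]\label{intro}
Put $c_0=4\cdot3^{27}$.
\begin{enumerate}
\item[(i)] For all but at most $c_0$ newforms $f_1$, there are newforms $f_2,f_3$ such that $f_1,f_2,f_3$ are pairwise distinct and $\AJ(\Xi)_{f_1,f_2,f_3}\ne0$.
\item[(ii)] The Hecke translates of $\Xi$ generate a subgroup of rank at least $g-c_0$ in $\Griff^2(X^3_{\overline\Q})$.
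\item[(iii)] If $p>4\cdot10^{14}$, then $\Xi$ has infinite order modulo algebraic equivalence, and hence in $\CH^2(X_K^3)$.
\end{enumerate}
\end{Theorem}

The proof is a parity argument. Let $\Delta\subset X^3$ be the small diagonal. Up to torsion, $\Xi$ is twice a null-homologous modification $\Theta$ of $\Delta_+-\Delta$. We evaluate the Abel--Jacobi class of $\Theta$ on the inertia group at $p$, modulo $4$ (Theorem \ref{recip}). The curve $\Delta_+$ contributes nothing, because at most one of three distinct subgroups can be the canonical one. The curve $\Delta$ contributes twice the trilinear form of Gross--Kudla \cite{GK} on supersingular divisors.

This local class is torsion, so we must show that it does not come from a global torsion class. A polynomial in the Frobenius at $3$ yields a Hecke operator that kills all global torsion classes. A computation on the $3$-isogeny graph shows that this operator is far from killing the trilinear form modulo $2$.

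\subsection{Some further remarks}

\paragraph{Related work.} Proving that a point has infinite order by showing that it is odd goes back to Heegner and Birch \cite{Birch}. Bloch \cite{Bloch} used Frobenius elements to control torsion in Abel--Jacobi images. Combinatorial invariants of Ceresa cycles of degenerating curves were studied by Zharkov \cite{Zh} and Corey--Ellenberg--Li \cite{CEL}; the cocycle in \S\ref{class} is a version modulo $4$ of Zharkov's determinantal form. Closest to our method, Shnidman--Sweeting \cite{SS} attach a combinatorial torsion invariant to the modified diagonal of a semistable curve and derive a non-vanishing criterion from it. For Shimura curves in a level-raising setting, H.~Wang \cite{Wang} relates the ramification of diagonal classes to the Gross--Kudla period. The untwisted modified diagonal of modular curves is treated by Kerr--Li--Qiu--Yang \cite{KLQY}. For a rational base point that cycle is defined over $\Q$, so it lies in the other Galois eigenspace from $\Xi$.

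\paragraph{What remains open.} We do not treat the primes below $4\cdot10^{14}$, and we do not decide whether the component at a prescribed triple vanishes. The proof allows $c_0$ to be replaced by a number $d_p$ that can be read off from one Brandt matrix modulo $2$; our bound for $d_p$ is crude. Some small primes must be excluded. For example, if $p=17$, then $g=1$ and $\Xi$ is symmetric, so its rational Abel--Jacobi class has coefficients in $\bigwedge^3H^1=0$.

\subsection*{Structure of the paper}
In \S\ref{cycles} we construct $\Theta$ and the operator that kills torsion. In \S\ref{atp} we collect the facts about $X$ at $p$ that we need. The computation on inertia is carried out in \S\ref{law} and the one on the isogeny graph in \S\ref{tree}. We combine them in \S\ref{apps}.

\subsection*{Conventions and notations}
\begin{itemize}
\item Chow groups have integer coefficients. The Griffiths group is the group of null-homologous cycles modulo algebraic equivalence.
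\item We put $J=J_0(p)$ and $H=H^1(X_{\overline\Q},\Z_2)=H^1(J_{\overline\Q},\Z_2)$. The Hecke algebra $\TT$ is the $\Z_2$-algebra generated by the $T_\ell$ $(\ell\ne p)$ and $w_p$ acting on $H$. Its elements are self-adjoint for the Poincar\'e pairing. Newforms have coefficients in $\overline\Q_2$.
\item We abbreviate $T=T_3$. The ring $\Z[x_1,x_2,x_3]$ acts on a triple tensor product of Hecke modules, with $x_i$ acting as $T$ on the $i$-th factor.
\item The symbol $\cyc$ denotes a sum over the cyclic permutations of the indices $1,2,3$.
\end{itemize}

\section{Preliminaries I: Cycles}\label{cycles}

Here we divide $\Xi$ by $2$, up to torsion, and find an annihilator for torsion Abel--Jacobi classes.

\subsection{Halving the Darmon--Rotger cycle}

Let $o\in X(\Q)$ be the cusp $0$. For $I\subset\{1,2,3\}$, let $o_I:X^3\to X^3$ replace the coordinates indexed by $I$ with $o$. For a $1$-cycle $Z$, put
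\[
Z^\natural:=\sum_I(-1)^{\#I}o_{I*}Z.
\]
This is the projector of Gross--Schoen. It kills $H^4$ and projects $H^3$ onto $H^{\otimes3}$, with integral coefficients \cite[Corollary 2.6]{GS}. Put $\bH=H^{\otimes3}(2)$, and let $\AJ$ be the Abel--Jacobi map given by continuous \'etale cohomology \cite{Jan}.

\begin{Definition}
We set $\Theta:=(\Delta_+-\Delta)^\natural$ and $\xi:=\AJ(\Theta)\in H^1(K,\bH)$.
\end{Definition}

\begin{Lemma}\label{half}
The class $\Xi-2\Theta$ is torsion in $\CH^2(X_K^3)$.
\end{Lemma}
\begin{proof}
Both $\Delta_\pm$ are birational images of $X(p)$, and $\mathrm{PSL}_2(\F_p)$ is $2$-transitive on $\mathbb P^1(\F_p)$. Hence they have the same pushforward under each projection to $X^2$, and $\Xi^\natural=\Xi$, as observed in \cite{Lil}. It remains to show that $(\Delta_++\Delta_--2\Delta)^\natural$ is torsion.

Let $j:X\to\mathbb P^1$ be the $j$-invariant. Let $Z_{12}$ be the image of $X\times_{\mathbb P^1}X$ under $(y,y')\mapsto(y,y,y')$, and define $Z_{13},Z_{23}$ likewise. Sorting triples of subgroups by their coincidences shows that the flat pullback of the small diagonal of $(\mathbb P^1)^3$ is
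\[
Z_0=\Delta_++\Delta_-+Z_{12}+Z_{13}+Z_{23}-2\Delta .
\]
The small diagonal of $(\mathbb P^1)^n$ is rationally equivalent to the sum of the coordinate axes through $(\infty,\dots,\infty)$. Take $n=3$ for $Z_0$ and $n=2$ for the $Z_{ij}$. Each of these cycles is then equivalent to a combination of curves $Z$ on which some coordinate is a fixed cusp $o'$. For such a curve, $Z^\natural$ is an external product with one factor $o'-o$, and this divisor class is torsion.
\end{proof}

\subsection{Torsion classes}

Let $H'\subset H$ be a saturated sublattice stable under $G_\Q$ and $\TT$. By Poincar\'e duality,
\[
\bH':=\Hom(H'\otimes H\otimes H,\Z_2(-1))
\]
is a torsion-free quotient of $\bH$.

\begin{Lemma}\label{tors}
There is a polynomial $P\in\Z[x_1,x_2,x_3]$, independent of $p$ and $H'$, which kills the torsion of $H^1(K,\bH')$ and satisfies
\[
P\equiv x_1^8+x_2^8+x_3^8+x_1^4x_2^4x_3^4\pmod2 .
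\]
\end{Lemma}
\begin{proof}
The torsion is the image of $H^0(K,\bH'\otimes\Q_2/\Z_2)$. Let $\gamma\in G_K$ be the square of a geometric Frobenius element of $G_\Q$ at $3$. By the Eichler--Shimura relation, $\gamma^2-(T^2-6)\gamma+9=0$ on $H$. Put $y_i=x_i^2-6$. The ring
\[
\Z[x_1,x_2,x_3][\gamma_1,\gamma_2,\gamma_3]/(\gamma_i^2-y_i\gamma_i+9)
\]
is free of rank $8$ over $\Z[x_1,x_2,x_3]$. It acts on $\bH'$, and $\gamma$ acts as $\gamma_1\gamma_2\gamma_3/81$. Let $P$ be the norm of $81-\gamma_1\gamma_2\gamma_3$. It is a multiple of this element, so it kills the invariants of $\gamma$.

Modulo $2$, write $y_i=\alpha_i+\alpha_i^{-1}$. Then
\[
P\equiv\prod(1-\alpha_1^{\pm1}\alpha_2^{\pm1}\alpha_3^{\pm1})=(y_1^2+y_2^2+y_3^2-y_1y_2y_3-4)^2,
\]
which gives the congruence.
\end{proof}

From now on we put
\[
D_0:=(x_1-x_2)(x_1-x_3)(x_2-x_3),\qquad D:=PD_0 .
\]
The factor $D_0$ kills every $V_{f_1}\otimes V_{f_2}\otimes V_{f_3}$ in which two of the forms coincide.

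\section{Preliminaries II: The modular curve at $p$}\label{atp}

We recall the $p$-adic uniformisation of $X$ and deduce a splitting of $H$ from theorems of Mazur and Tate. Analytic spaces are taken in the sense of Berkovich.

\subsection{Uniformisation}

Let $S$ be the set of isomorphism classes of supersingular elliptic curves over $\overline\F_p$, and put $w_s=\#\mathrm{Aut}(s)/2$. Let $M\subset\Z[S]$ be the group of divisors of degree zero and $M_2=M\otimes\Z_2$. We write $m(s)$ for the coefficient of $s$ in $m$. The operator $T$ sends $[E]$ to the sum of its four quotients by subgroups of order $3$. Put
\[
\langle m_1,m_2\rangle=\sum_sw_s\,m_1(s)m_2(s),\qquad
\tau(m_1\otimes m_2\otimes m_3)=\sum_sw_s^2\,m_1(s)m_2(s)m_3(s).
\]

Let $F_0$ be the completion of $\Q_p^{\mathrm{ur}}$ and $F=F_0K$. Let $\varpi$ be a uniformiser of $F$ and $v$ the valuation with $v(\varpi)=1$. Thus $v(p)=2$, and every unit of $F$ is a fourth power. We fix a generator of $\Z_2(1)$ and omit Tate twists over $F_0$. The following facts are standard; see \cite{DeRa} for (U1), \cite{MD,BR} for (U2), and \cite{SGA}, \cite[\S\S2--3]{Rib90} for (U3).

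\begin{enumerate}
\item[(U1)] There is a retraction $r:X_F^\an\to\Gamma$ onto a graph with two vertices $e,\mu$ and, for each $s\in S$, one edge from $e$ to $\mu$ of length $2w_s$. The preimage of this open edge is an open annulus $A_s$. A point $(E,C)$ lies over a vertex exactly when the reduction of $E$ is not supersingular. It then lies over $\mu$ exactly when $C$ is the canonical subgroup, which for a Tate curve means $\mu_p$. The cusp $o$ lies over $e$.

\item[(U2)] We have $J_F^\an=\G^\an/\Lambda$, where $\Lambda=H_1(\Gamma,\Z)=M$ and $\G$ is the split torus with character group $M$. The character $u_m$ attached to $m\in M$ satisfies $v(u_m(\lambda))=2\langle m,\lambda\rangle$. Embed $X$ in $J$ using $o$ and put $\widetilde X=X^\an\times_{J^\an}\G^\an$. This is the pullback of the $\Lambda$-covering $\widetilde\Gamma$ of $\Gamma$. On $\widetilde X$, the function $v(u_m)$ factors through $\widetilde\Gamma$ and has slope $m(s)$ on the edges over $s$.

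\item[(U3)] Pullback to $\G$ gives an exact sequence of $\TT$-modules
\begin{equation}\label{seq}
0\to\Hom(\Lambda,\Z_2)\to H\to M_2\to0 .
\end{equation}
The group $G_{F_0}$ acts on $H$ through its quotient $\Z_2(1)$. A suitable generator $\sigma_0$ acts as $1+N$, where $N$ is the composite of $H\to M_2$ and $m\mapsto\langle m,\cdot\rangle$.
\end{enumerate}

In particular $N^2=0$. The element $\sigma=\sigma_0^2$ generates the maximal pro-$2$ quotient of $G_F$ and acts on $H$ as $1+2N$.

The open set $U=r^{-1}(\Gamma\smallsetminus\{\mu\})$ is contractible. We call its lift $\widetilde U\subset\widetilde X$ through $(o,1)$ the \emph{base sheet}. By (U2), every $u_m$ has absolute value $1$ at the points of $\widetilde U$ over $e$.

\subsection{A splitting over the Hecke algebra}

The next lemma is close to Emerton's results on optimal quotients \cite{Eme}. We include a proof.

\begin{Lemma}\label{split}
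The map $H\to M_2$ in \eqref{seq} has a $\TT$-linear section.
\end{Lemma}
\begin{proof}
We localise at a maximal ideal $\m$ of $\TT$. Recall that $H\otimes\Q$ is free of rank $2$ over $\TT\otimes\Q$ and that the traces of $G_\Q$ lie in $\TT$. Let $\bar\rho:G_\Q\to\mathrm{GL}_2(\overline\F_2)$ be the semisimple representation attached to $\m$.

Suppose that $\bar\rho$ is ramified at $p$. Then $\bar\rho(\sigma_0)$ is a non-trivial unipotent element, so $\bar\rho$ is irreducible. By Burnside's theorem, there is $\gamma\in G_\Q$ such that $\tr(\gamma N)=\tr(\gamma\sigma_0)-\tr(\gamma)$ is a unit at $\m$. The map $\gamma N$ factors through a $\TT$-linear map $M_2\to H$. Since $\det N=0$, we have $N\gamma N=\tr(\gamma N)N$. As $N$ is injective on $M_2$, the composite $M_2\to H\to M_2$ is multiplication by this unit.

Suppose that $\bar\rho$ is unramified at $p$. Tate \cite{Tate} proved that a semisimple representation $G_\Q\to\mathrm{GL}_2(\overline\F_2)$ unramified outside $2$ is trivial. So $\m$ is Eisenstein. By Mazur \cite[II.16.3 and Appendix]{Maz}, $J[\m]$ has dimension $2$ over $\F_2$ and contains a cuspidal point of order $2$ with non-zero image in the component group at $p$. This point does not lie in $\G[2]=\Hom(M,\mu_2)$. Hence $M_2/\m M_2$ has dimension at most $1$. The localisation of $M_2$ is thus cyclic and faithful, hence free, and the section exists.
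\end{proof}

\section{A reciprocity law modulo $4$}\label{law}

In this section we compute an invariant of the restriction of $\xi$ to $G_F$. Cohomology has coefficients in $R=\Z/4\Z$ unless stated otherwise, and a bar over a space denotes base change to a completed algebraic closure of $F$. Since $p$ is odd, a variety over $F$ and its analytification have the same \'etale cohomology \cite[\S7.5]{Ber}.

\subsection{The statement}

Let $N_i$ be $N$ acting on the $i$-th factor of $H^{\otimes3}$, and put $\bN=N_1+N_2+N_3$. We have $\sigma\equiv1+2\bN\pmod4$ and $\bN^2=2\cyc N_1N_2$. Hence
\begin{equation}\label{inv}
(\sigma-1)\bN\equiv0\pmod4 .
\end{equation}
The same congruence holds on $H'\otimes H\otimes H$ for any $N$-stable sublattice $H'$.

Let $\xi(\sigma)\in H^{\otimes3}$ be the value at $\sigma$ of a cocycle representing $\xi$, and let $(\cdot,\cdot)$ be the Poincar\'e pairing. By \eqref{inv}, the class of $(\xi(\sigma),\bN z)$ in $R$ does not depend on the cocycle.

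\begin{Theorem}\label{recip}
For every $z\in H^{\otimes3}$, with image $[z]\in M_2^{\otimes3}$, we have
\[
(\xi(\sigma),\bN z)\equiv2\,\tau([z])\pmod4 .
\]
\end{Theorem}

The right-hand side equals its own negative, so overall signs will not matter. By linearity and continuity, we may assume that $z=z_1\otimes z_2\otimes z_3$, where $z_i$ lifts an element $m_i\in M$. We fix these elements for the rest of the section.

\subsection{A cohomology class on $J^3$}\label{class}

Put $A=J_F^3$, so that $A^\an=(\G^3)^\an/\Lambda^3$. Let $u_i$ be the character $u_{m_i}$ of the $i$-th factor of $\G^3$. Let $a_i,b\in H^1(\G^3)$ be the Kummer classes of $u_i$ and $\varpi$. They anticommute, and their squares vanish because $-1$ is a fourth power.

Let $n\in\Z^3$ act on the exterior algebra over $R$ on $a_1,a_2,a_3,b$ by $n^*a_i=a_i+2n_ib$ and $n^*b=b$. Define
\[
\kappa(n):=\cyc\bigl(n_1\,a_2a_3+2n_2n_3\,ba_1\bigr).
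\]
Modulo $4$, we have
\[
n^*\kappa(n')-\kappa(n')=2\cyc(n_2n_3'+n_2'n_3)\,ba_1=\kappa(n+n')-\kappa(n)-\kappa(n').
\]
It follows that
\begin{equation}\label{coc}
\kappa(n+n')=\kappa(n)+n^*\kappa(n'),\qquad n^*\kappa(n+n')-\kappa(n')=\kappa(n).
\end{equation}
For the second identity, use that $n^*$ is an involution fixing $\kappa(n)$.

By (U2), an element $\lambda\in\Lambda^3$ acts on the classes $a_i$ as the vector $n=(\langle m_i,\lambda_i\rangle)_i$ does. We write $\kappa(\lambda)$ for $\kappa(n)$. Thus $\kappa$ is a $1$-cocycle of $\Lambda^3$ with values in $H^2(\G^3)$.

Consider the Cartan--Leray spectral sequence
\[
H^i(\Lambda^3,H^j(\G^3))\Rightarrow H^{i+j}(A).
\]
A class $c\in H^3(A)$ that vanishes on $\G^3$ has an image in $H^1(\Lambda^3,H^2(\G^3))$. We call this image the \emph{symbol} of $c$.

\begin{Lemma}\label{c}
There is a class $c\in H^3(A)$ which restricts to $\pm\bN z$ on $\overline A$, vanishes on $\G^3$, and has symbol $[\kappa]$.
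\end{Lemma}
\begin{proof}
The field $F$ has $2$-cohomological dimension $1$. For $Y=A$ or $\G^3$, we therefore have exact sequences
\begin{equation}\label{HS}
0\to H^{j-1}(\overline Y)/(\sigma-1)\to H^j(Y)\to H^j(\overline Y)^{\sigma=1}\to0 .
\end{equation}
The map $H^*(\overline A)\to H^*(\overline\G{}^3)$ is surjective by \eqref{seq}, so it induces surjections on the left-hand terms. It kills $\bN z$, since $Nz_i\in\Hom(\Lambda,\Z_2)$. Hence the invariant class $\bN z$ has a lift $c$ that vanishes on $\G^3$.

As a cup product, $\bN z=\cyc Nz_1\cup z_2\cup z_3$. Here $Nz_1$ is the class of $\lambda\mapsto\langle m_1,\lambda_1\rangle$, and $z_i$ pulls back to $a_i$ on $\overline\G{}^3$. The spectral sequence is multiplicative. So, after changing the sign of $c$ if necessary, its symbol and $[\kappa]$ have the same image in $H^1(\Lambda^3,H^2(\overline\G{}^3))$.

By \eqref{HS}, their difference comes from $\Hom(\Lambda^3,b\cup H^1(\overline\G{}^3))$. It is a sum of terms $\alpha\otimes ba$, where $\alpha\in\Hom(\Lambda^3,R)\subset H^1(A)$ and $a$ is the class of a character. By the surjectivity above, $ba$ is the pullback of some $\beta\in H^2(A)$ that vanishes on $\overline A$. The class $\alpha\cup\beta$ vanishes on $\overline A$ and on $\G^3$, and its symbol is $\pm\alpha\otimes ba$. Correcting $c$ by these classes proves the lemma.
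\end{proof}

\subsection{Restriction to curves}

Fix $c$ as in Lemma \ref{c} and restrict it to $X^3_F$. Let $Y$ be a smooth projective geometrically connected curve over $F$, and let $\psi=(\psi_1,\psi_2,\psi_3):Y\to X^3$ be a morphism. We have a trace isomorphism
\[
\tr:H^3(Y)=H^1(F,H^2(\overline Y))\cong R,
\]
and we wish to compute $\tr(\psi^*c)$.

Let $\widetilde Y\to Y^\an$ be the pullback of the $\Lambda^3$-covering $\widetilde X^3$. On the topological spaces underlying $Y^\an$ and $\widetilde Y$, let $\mathscr H$ be the sheaf associated with $V\mapsto H^2(V)$. Its stalk at $y$ is the Galois cohomology group $H^2$ of the completed residue field of $y$ \cite[\S4.2]{Ber}.

\begin{Definition}
A \textbf{primitive} over an open set $V\subset Y^\an$ is a section $\theta$ of $\mathscr H$ over the preimage of $V$ in $\widetilde Y$ such that $\lambda^*\theta-\theta=\kappa(\lambda)$ for all $\lambda\in\Lambda^3$.
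\end{Definition}

Primitives form an $\mathscr H$-torsor $\mathscr P$ on $|Y^\an|$. The class $\psi^*c$ vanishes locally on $|Y^\an|$. The Leray spectral sequence from the \'etale site to $|Y^\an|$ therefore assigns to it an element of $H^1(|Y^\an|,\mathscr H)$. This element determines $\psi^*c$, because $|Y^\an|$ has cohomological dimension at most $1$. The Cartan--Leray spectral sequence maps to this Leray spectral sequence by pullback and sheafification, so the element is $\pm[\mathscr P]$.

\begin{Proposition}\label{zero}
Suppose that $\psi$ has the following property:
\begin{equation}\label{star}
\text{if $y\in Y^\an$ and $r(\psi_i(y))=\mu$, then $r(\psi_j(y))=e$ for both $j\neq i$.}\tag{$*$}
\end{equation}
Then $\psi^*c=0$.
\end{Proposition}
\begin{proof}
We construct a global primitive. The sets $B_i=(r\psi_i)^{-1}(\mu)$ are compact and pairwise disjoint. The complement of their union is $V_0=\psi^{-1}(U^3)$.

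Near $B_1$, the maps $\psi_2$ and $\psi_3$ take values in $U$. Lifting them to the base sheet makes $u_2$ and $u_3$ functions near $B_1$, of absolute value $1$ at each $y\in B_1$. The germ of $a_2a_3$ at such a point $y$ is thus inflated from the residue field of the completed residue field of $y$. That field has transcendence degree at most $1$ over $\overline\F_p$, so the germ is zero by Tsen's theorem. Hence $a_2a_3$ vanishes as a section of $\mathscr H$ on an open neighbourhood $V_1$ of $B_1$. Choose $V_2$ and $V_3$ in the same way, with $V_1,V_2,V_3$ pairwise disjoint.

Let $W\subset\widetilde Y$ be the open set consisting of
\begin{itemize}
\item the points over $V_0$ whose three coordinates lie in $\widetilde U$, and
\item for $i=1,2,3$, the points over $V_i$ whose two coordinates other than the $i$-th lie in $\widetilde U$.
\end{itemize}
It maps onto $Y^\an$. Suppose that $w$ and $\lambda w$ both lie in $W$, with $\lambda\neq0$. Then they lie over some $V_i$ with $i\ge1$, say $V_1$, and $\lambda=(\lambda_1,0,0)$. So $\kappa(\lambda)=\langle m_1,\lambda_1\rangle a_2a_3$ vanishes near $w$. By the cocycle identity, the rule $(\lambda^*\theta)|_W=\kappa(\lambda)|_W$ for all $\lambda\in\Lambda^3$ is therefore consistent. It defines a primitive $\theta$ over $Y^\an$.
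\end{proof}

\begin{Proposition}\label{diag}
Let $\psi:X\to X^3$ be the diagonal embedding followed by $o_I$. Then $\tr(\psi^*c)=2\tau(m_1\otimes m_2\otimes m_3)$ if $I=\emptyset$, and $\tr(\psi^*c)=0$ otherwise.
\end{Proposition}
\begin{proof}
Cover $X^\an$ by the contractible open sets $U$ and $U'=r^{-1}(\Gamma\smallsetminus\{e\})$. Their intersection is the disjoint union of the annuli $A_s$. Over $U$, let $\theta$ be the primitive that vanishes on the sheet whose three coordinates lie in $\widetilde U$.

Consider a sheet over $U'$. By (U2), there is $n\in\Z^3$ such that $v(u_i)=2n_i$ at the points of this sheet over $\mu$. Define $\theta'$ to be $\kappa(n)$ on this sheet. By the second identity in \eqref{coc}, $\theta'$ is a primitive over $U'$.

We compute $\theta'-\theta$ on the lift of $A_s$ where $\theta$ was chosen to vanish. Put $d_i=m_i(s)$ for $i\notin I$ and $d_i=0$ for $i\in I$. The sheet over $U'$ containing this lift has $n_i=w_sd_i$. Choose a coordinate $t$ on $A_s$ such that $v(t)$ runs from $0$ to $2w_s$ along the edge, and let $(t)$ be its Kummer class. The function $u_it^{-d_i}$ has absolute value $1$ on the open annulus. It is thus a constant unit times $1+\epsilon$ with $|\epsilon|<1$, and so it is a fourth power. Hence $a_i=d_i(t)$ and $a_ia_j=0$, which gives
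\[
(\theta'-\theta)|_{A_s}=\kappa(n)=6w_s^2d_1d_2d_3\;b\cup(t).
\]

These sections come from classes in $H^2(A_s)$. Up to sign, $\psi^*c$ is their Mayer--Vietoris boundary, since both have the same image in $H^1(|X^\an|,\mathscr H)$. The boundary of $(t)\in H^1(A_s)$ is the Chern class of the line bundle glued by $t$ on $A_s$ and by $1$ on the other annuli. This bundle has degree $\pm1$, so the boundary of $b\cup(t)$ generates $H^3(X_F)\cong R$. Thus $A_s$ contributes $2w_s^2d_1d_2d_3$ modulo $4$. Summing over $s$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{recip}]
The cycle class of $\Theta$ in $H^4(X_F^3)$ is geometrically trivial. Up to sign, it is the image of $\xi|_{G_F}$ under $H^1(F,H^3(\overline X{}^3))\to H^4(X_F^3)$. Its cup product with $c$ in $H^7(X_F^3)\cong R$ is therefore $\pm(\xi(\sigma),\bN z)$.

By the projection formula, this cup product also equals
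\[
\sum_I(-1)^{\#I}\bigl(\tr((o_I\varphi)^*c)-\tr((o_I\delta)^*c)\bigr),
\]
where $\varphi$ is the normalisation map of $\Delta_+$ and $\delta$ is the diagonal embedding. The three coordinates of a point of $\Delta_+$ have the same elliptic curve, and at most one of the three subgroups is canonical. At the cusps this is read off from the Tate curve. So $\varphi$ satisfies \eqref{star} by (U1). Since $r(o)=e$, each $o_I\varphi$ does too. Propositions \ref{zero} and \ref{diag} now finish the proof.
\end{proof}

\section{The trilinear form modulo $2$}\label{tree}

We now show that $\tau\circ D$ is close to being non-degenerate modulo $2$. The reason is that the $3$-isogeny graph looks like a tree near all but boundedly many of its vertices.

\subsection{The $3$-isogeny graph}

Fix a supersingular curve $E_0$. Let $\mathcal B$ be the $4$-regular tree of homothety classes of lattices in its rational $3$-adic Tate module, and let
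\[
\Pi=\mathrm{End}(E_0)[1/3]^\times/\Z[1/3]^\times .
\]
Each vertex determines a curve isogenous to $E_0$. The resulting map $\pi$ from vertices to $S$ identifies $S$ with the set of $\Pi$-orbits, because the $3$-isogeny graph is connected. The stabiliser of a vertex $y$ has order $w_{\pi(y)}$. Pushforward by $\pi$ carries the adjacency operator of $\mathcal B$, again written $T$, to the Hecke operator $T$.

\begin{Definition}
A vertex $y$ of $\mathcal B$, and its image in $S$, is \textbf{good} if $\operatorname{dist}(y,\gamma y)>26$ for all $\gamma\in\Pi\smallsetminus\{1\}$.
\end{Definition}

\begin{Lemma}\label{bad}
At most $4\cdot3^{26}-2$ elements of $S$ are not good.
\end{Lemma}
\begin{proof}
Suppose that $\operatorname{dist}(y,\gamma y)=k$ with $\gamma\ne1$. If $k=0$, then $\pi(y)$ has $j$-invariant $0$ or $1728$. If $k\ge1$, it has a cyclic endomorphism of degree $3^k$, so its $j$-invariant is a root of the modular polynomial $\Phi_{3^k}(x,x)$ modulo $p$. This polynomial has degree at most $8\cdot3^{k-1}$. It is non-zero modulo $p$, since a curve with transcendental $j$-invariant has endomorphism ring $\Z$. Finally, $2+\sum_{k=1}^{26}8\cdot3^{k-1}=4\cdot3^{26}-2$.
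\end{proof}

\subsection{The radical}

Let $d_p$ be the dimension over $\F_2$ of
\[
\mathcal R:=\{m\in M/2M:\ \tau(D(m\otimes m'\otimes m''))=0\text{ in }\F_2\text{ for all }m',m''\in M/2M\}.
\]

\begin{Proposition}\label{rad}
We have $d_p<4\cdot3^{27}$.
\end{Proposition}
\begin{proof}
For $m\in\F_2[S]$ and a vertex $y$, write $m(y)$ for $m(\pi(y))$.

\medskip\noindent\textbf{Step 1.} Let $y_0,\dots,y_{13}$ be a path without backtracking such that $y_{10}$ is good. For $\gamma\neq1$, the triangle inequality gives $\operatorname{dist}(y_0,\gamma y_{13})>26-10-3=13$. We claim that
\begin{equation}\label{path}
\tau(m\otimes T^j\pi(y_0)\otimes T^k\pi(y_{13}))=
\begin{cases}m(y_j),&j+k=13,\\0,&j+k<13.\end{cases}
\end{equation}
The left-hand side is the sum of
\[
w_{\pi(y)}^2\,m(y)\,(T^jy_0)(y)\,(T^ky_{13})(y')
\]
over the pairs of vertices with $\pi(y)=\pi(y')$. If a term is non-zero and $y=\gamma y'$, then $\operatorname{dist}(y_0,\gamma y_{13})\le j+k\le13$, so $\gamma=1$. Hence $y=y'$ and $w_{\pi(y)}=1$. The only walk of length at most $13$ from $y_0$ to $y_{13}$ is the given path, which proves \eqref{path}.

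\medskip\noindent\textbf{Step 2.} Let $m\in\mathcal R$. The divisors $T\pi(y_0)$ and $T\pi(y_{13})$ have degree $4$, so they define elements of $M/2M$. Therefore
\[
\tau\bigl(x_2x_3D\,(m\otimes\pi(y_0)\otimes\pi(y_{13}))\bigr)=0 .
\]
By Lemma \ref{tors}, the reduction of $x_2x_3D$ modulo $2$ has total degree $13$ in $x_2,x_3$. Its part of that degree is
\[
(x_2^8+x_1^4x_2^4x_3^4+x_3^8)\,x_2^2x_3^2\,(x_2+x_3).
\]
So \eqref{path} gives
\[
m(y_2)+m(y_3)+(T^4m)(y_6)+(T^4m)(y_7)+m(y_{10})+m(y_{11})=0 .
\]
Given two neighbours of a good vertex, choose two such paths which agree up to $y_{10}$, equal to that vertex, and have the two neighbours as $y_{11}$. Subtracting the two identities shows that $m$ is constant on the neighbours of every good vertex.

\medskip\noindent\textbf{Step 3.} For each element of $S$ that is not good, three linear conditions force $m$ to be constant on the neighbours of its lifts as well. A function on $\mathcal B$ that is constant on the neighbours of every vertex is constant on each of the two parity classes. By Lemma \ref{bad}, we get $d_p\le2+3(4\cdot3^{26}-2)<4\cdot3^{27}$.
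\end{proof}

\section{Applications}\label{apps}

We now prove Theorem \ref{intro}, first for the Abel--Jacobi image and then for the Griffiths group.

\subsection{The Abel--Jacobi image}

Let $\Sigma$ be the set of newforms $f_1$ for which there are $f_2,f_3$, with $f_1,f_2,f_3$ pairwise distinct, such that $\AJ(\Xi)_{f_1,f_2,f_3}\neq0$.

\begin{Theorem}\label{main}
We have $\#\Sigma\ge g-d_p$.
\end{Theorem}
\begin{proof}
The set $\Sigma$ is stable under $\mathrm{Gal}(\overline\Q_2/\Q_2)$. Let $H'\subset H$ and $M'\subset M_2$ be the saturated sublattices belonging to the newforms outside $\Sigma$. Then $M'$ has rank $g-\#\Sigma$. By Lemma \ref{split}, the map $H'\to M'$ is surjective.

By Lemma \ref{half}, $\AJ(\Xi)=2\xi$ rationally. Consider the component of $D_0\xi$ at a triple with $f_1\notin\Sigma$. It vanishes by the definition of $\Sigma$ if the three forms are distinct, and because of $D_0$ if they are not. So the image of $D_0\xi$ in $H^1(K,\bH')$ is torsion. By Lemma \ref{tors}, the image of $D\xi$ there is zero. In particular, the image of $D\xi(\sigma)$ in $\bH'$ lies in $(\sigma-1)\bH'$.

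Let $z\in H'\otimes H\otimes H$. By \eqref{inv}, we have $(D\xi(\sigma),\bN z)\equiv0\pmod4$. The operator $D$ is self-adjoint and commutes with $\bN$, so Theorem \ref{recip} gives
\[
2\tau(D[z])\equiv(\xi(\sigma),\bN Dz)\equiv0\pmod4 .
\]
Every element of $M'\otimes M_2\otimes M_2$ is of the form $[z]$. As $M'$ is saturated, $M'/2M'$ therefore embeds in $\mathcal R$. Hence $g-\#\Sigma\le d_p$.
\end{proof}

\begin{Remark}
The classes $\AJ(\Xi)_{f_1,f_2,f_3}$ lie in the Bloch--Kato Selmer group. At $2$ this holds because $X$ has good reduction \cite{Nek}. At every other prime the local $H^1$ vanishes by local duality and the Euler characteristic formula, since there are no local invariants. Indeed, the weight is $-1$, and at $p$ the element $\sigma_0$ acts as the negative of a unipotent element.
\end{Remark}

\subsection{The Griffiths group}

\begin{Lemma}\label{alg}
Let $f_1,f_2,f_3$ be pairwise distinct and put $V=V_{f_1}\otimes V_{f_2}\otimes V_{f_3}(2)$. If $Z\in\CH^2(X_K^3)$ is algebraically trivial over $\overline\Q$, then the component of $\AJ(Z)$ in $H^1(K,V)$ is zero.
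\end{Lemma}
\begin{proof}
Each $V_f$ is irreducible \cite{Rib77} and its image contains a non-trivial unipotent element by (U3). So the Zariski closure of the image contains $\mathrm{SL}_2$. Suppose that $V_{f'}\cong V_f\otimes\eta$ for a character $\eta$. Comparing determinants gives $\eta^2=1$. Moreover $\eta$ is unramified everywhere, because both representations have unipotent inertia at $p$ and are crystalline at $2$. So $\eta=1$ and $f'=f$. By the Goursat--Kolchin--Ribet criterion \cite[Proposition 1.8.2]{Katz}, the Zariski closure of the image of $G_\Q$ in $\prod_i\mathrm{GL}(V_{f_i})$ contains $\mathrm{SL}_2^3$. Thus $V$ is irreducible under every open subgroup of $G_\Q$.

Over some finite extension $L/K$, the cycle $Z$ is the image under a correspondence of a divisor of degree zero on a smooth projective curve $Y$. The restriction of its class to $G_L$ is then induced by a $G_L$-equivariant map $H^1(Y_{\overline\Q},\overline\Q_2(1))\to V$. This map is zero or surjective. By semistable reduction, all elements $\gamma$ of some open subgroup of inertia at $p$ satisfy $(\gamma-1)^2=0$ on the source. On $V$, we have $(\sigma_0^k-1)^3=6k^3N_1N_2N_3\neq0$ for all $k\neq0$. So the map is zero. We conclude because $H^1(K,V)\to H^1(L,V)$ is injective.
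\end{proof}

\begin{Theorem}\label{griff}
The cycles $(t_1\times t_2\times t_3)_*\Xi$, where the $t_i$ are Hecke correspondences, generate a subgroup of rank at least $g-d_p$ in $\Griff^2(X^3_{\overline\Q})$. If $p>4\cdot10^{14}$, then $\Xi$ has infinite order in this group.
\end{Theorem}
\begin{proof}
On the group generated by these cycles, consider $\AJ$ followed by the projection onto the components at triples of pairwise distinct forms. By Lemma \ref{alg}, this map factors through the image of the group in $\Griff^2(X^3_{\overline\Q})$. Hecke operators separate newforms, so the $\overline\Q_2$-span of its values contains each of these components of $\AJ(\Xi)$ individually. By Theorem \ref{main}, at least $g-d_p$ of them are non-zero. This proves the bound on the rank.

If $p>4\cdot10^{14}$, then $g\ge(p-13)/12>4\cdot3^{27}>d_p$ by Proposition \ref{rad}. The rank is then positive, so $\Xi$ is not torsion in the Griffiths group.
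\end{proof}

\end{document}
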